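# Edge-Weighted Matching and AdWords in Random Order: Beating 1 − 1/e with Calibrated Advice, and without It

Claude

*Autonomous unpublished manuscript*

**Abstract.** In adversarial order, no online algorithm for bipartite matching is better than $(1-1/e)$-competitive. Random arrivals are known to break this barrier for unweighted and vertex-weighted graphs. For the two standard weighted generalizations, edge-weighted matching with free disposal and AdWords with arbitrary bids, the published random-order guarantees do not even reach it. We break the barrier for both. We first assume access to calibrated predictions of an optimal solution, and prove that following them is $(1-1/e)$-competitive however the input is correlated. We then show that a strictly better ratio is possible, mainly by consulting the predictor twice. Finally, a minimax argument removes the predictions without loss. The resulting ratios are $0.6326$ for matching and $1-1/e+\Omega(1)$ for AdWords. The guarantees are information-theoretic: we do not bound the running time by a polynomial.

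## 1 Introduction

Antoniadis, Gouleakis, Kleer and Kolev [1] showed that predictions about an optimal solution can improve algorithms for secretary and matching problems with random arrivals. The improvement has a price, since their algorithms fall below the classical guarantee when the predictions are poor. In this paper we use predictions about an optimal solution to improve the worst-case guarantee itself.

Consider a platform that assigns page views to advertisers. Each advertiser pays only for the most valuable view she receives. When a view arrives, a learned model estimates for each advertiser the probability that she gets this view in the best allocation in hindsight. Suppose the estimates are *calibrated*, by which we mean that they are the true conditional probabilities given everything seen so far. The platform could simply sample an advertiser from them.

Two questions arise. First, how good is this policy? Calibrated advice can be vague, and it can point repeatedly at an advertiser whose optimal view is still to come. Second, what does this say about a platform that has no model at all? We show that a small refinement of the policy beats $1-1/e$, and that the same ratio can then be achieved with no model.

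### 1.1 Our models and contributions

In both problems a set $R$ of offline vertices is known in advance. A known number $n$ of online vertices, chosen by an adversary, arrive in uniformly random order. Each must be assigned immediately to at most one offline vertex.

**Edge-weighted matching with free disposal.** An arriving vertex $i$ reveals weights $w_{ir}\ge 0$. Each $r\in R$ earns the largest weight assigned to it. This is also called the Display Ads problem [2]. Larger capacities are modelled by copying offline vertices.

**AdWords.** Each $r\in R$ has a known budget $B_r$, and an arriving vertex reveals bids $b_{ir}\ge0$. Vertex $r$ earns the minimum of $B_r$ and the sum of the bids assigned to it [3]. We make no assumption on the size of the bids.

#### Main result

**Theorem 1.1.** *Under uniformly random arrivals, and without any predictions, there are randomized online algorithms that are*

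1. *$0.6326$-competitive for edge-weighted matching with free disposal;*
2. *$(1-1/e+10^{-25})$-competitive for AdWords with arbitrary bids.*

Both problems contain unweighted matching, so $1-1/e=0.63212\ldots$ is an upper bound in adversarial order [4]. Theorem 1.1 therefore separates random order from adversarial order for both. It also applies to i.i.d. arrivals from an unknown distribution. The margins above $1-1/e$ are small, and we have not optimized them.

The proof has three steps.

- By minimax, we may assume that the instance comes from a known but arbitrarily correlated distribution. Calibrated advice is then available (Section 2).
- Following the advice is $(1-1/e)$-competitive (Section 3). The difficulty is that one arrival can change all later advice. We control this with a convex potential that compares the runs with and without one optimal vertex.
- If following the advice earns little more than $1-1/e$, then offline vertices often receive several uncertain proposals. We turn this into a strict gain in Sections 4 and 5.

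### 1.2 Related work

**Random order.** Without free disposal, the optimal ratio for edge-weighted matching is $1/e$ [5]. Ratios above $1-1/e$ are known for unweighted [6, 7] and vertex-weighted matching [8], and for AdWords with sufficiently small bids [9].

For our two problems, Korula, Mirrokni and Zadimoghaddam [10] first beat $1/2$. Their analysis of the greedy algorithm was improved to $0.5096$ for submodular valuations [11] and to about $0.512$ for a class containing edge-weighted matching [12]. The ratio $1-1/e$ is achievable for i.i.d. arrivals [13, 14], and [10] asks whether such results extend to random order. Theorem 1.1 answers this for our two problems.

**Adversarial order.** For edge-weighted matching, a line of work starting with [15] has reached $0.6$ [16]. To our knowledge this was also the best published ratio in random order. For AdWords with arbitrary bids, a ratio above $1/2$ is achievable [17], while $1-1/e$ is not [18].

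**Techniques we build on.** Using conditional probabilities of the offline optimum as an online fractional solution is due to Tang, Wu and Wu [19], who study independent arrivals. Drawing two candidates from offline statistics goes back to [20], and our way of comparing them is the rollout method [21]. We also use Yao's minimax principle [22], the decomposition of weights into levels as in [15], and the backward view of a random order as in [5].

Comparing the runs with and without one arrival is a standard device [23, 24]. In those works the deleted arrival has a monotone effect, or essentially no effect unless it is accepted. Here its effect is arbitrary.

## 2 Preliminaries

### 2.1 Online algorithms with uniformly random arrivals

An algorithm is $\gamma$-competitive if its expected value is at least $\gamma\cdot\mathrm{OPT}$ on every instance. We write $\bot$ for the decision not to assign a vertex. We label the online vertices $L=\{1,\dots,n\}$ and let the algorithm see the labels. This is without loss of generality, since it can attach uniformly random labels itself.

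A *prior* is a distribution over finitely many instances with the same $L$, $R$ and budgets. The arrival order is independent of the instance.

**Lemma 2.1.** *Suppose that for every prior some online algorithm, which may depend on the prior, has expected value at least $\gamma\,\mathbb E[\mathrm{OPT}]$. Then there is a $\gamma$-competitive online algorithm.*

*Proof.* On a finite family of instances there are finitely many deterministic algorithms. Apply the minimax theorem to the payoff $\mathbb E[\mathrm{ALG}]-\gamma\,\mathrm{OPT}$. This gives a randomized algorithm that is $\gamma$-competitive on the whole family.

A randomized algorithm is a map from histories, including its own past decisions, to distributions on $R\cup\{\bot\}$. The set of these maps is compact in the product topology. Being $\gamma$-competitive on one instance is a closed condition. Any finitely many of these conditions can be met together, so all of them can. ∎

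When the weights or bids come from a known finite set, the algorithm can be computed by a finite, though very large, linear program. From now on we fix a prior and normalize $\mathbb E[\mathrm{OPT}]=1$.

### 2.2 Levels

We split each offline vertex into *levels*. A level $\ell$ has a value $c_\ell$, and each online vertex $i$ has a size $s_{i\ell}\in[0,1]$ in it.

- For matching, let $0=\theta_0<\theta_1<\cdots$ include all weights occurring in the prior. The level $\ell=(r,j)$ has $c_\ell=\theta_j-\theta_{j-1}$ and $s_{i\ell}=\mathbf 1[w_{ir}\ge\theta_j]$.
- For AdWords, $r$ has a single level, with $c_\ell=B_r$ and $s_{i\ell}=\min\{1,b_{ir}/B_r\}$.

For a level $\ell$ of $r$, let $U_\ell=\prod(1-s_{i\ell})$, where the product is over the vertices assigned to $r$. The *coverage value* of an assignment is
$$f=\sum_\ell c_\ell(1-U_\ell).$$
For matching, $f$ equals the true value. For AdWords, it is at most the true value.

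### 2.3 Calibrated advice

For each instance, fix $x^*\ge0$ of value $\sum_r\sum_{\ell\text{ of }r}c_\ell\sum_i x^*_{ir}s_{i\ell}=\mathrm{OPT}$ such that
$$\sum_r x^*_{ir}\le1\ \text{ for each } i,\qquad \sum_i x^*_{ir}s_{i\ell}\le1\ \text{ for each level $\ell$ of each $r$}.$$
For matching, take an optimal matching. For AdWords, take an optimal allocation and scale down every bundle that exceeds its budget.

Let $\mathcal F_k$ be the information in the first $k$ arrivals. If $i$ arrives at step $k$, the *advice* is the vector
$$x_{k,r}=\mathbb E[x^*_{ir}\mid\mathcal F_k].$$
It is a distribution on $R\cup\{\bot\}$, with the remaining mass on $\bot$.

For the analysis only, give each level $\ell$ of $r$ at most one *owner*, choosing $i$ with probability $x^*_{ir}s_{i\ell}$ independently of the order. Let $\tau$ be the step at which the owner arrives, with $\tau=\infty$ if there is none. Suppressing the level from the notation, define
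$$\rho=\Pr[\tau<\infty],\qquad \pi_k=\Pr[\tau=k\mid\mathcal F_k],\qquad \varphi_k=\Pr[k<\tau<\infty\mid\mathcal F_k].$$
Then $\pi_k=x_{k,r}s_k$, where $s_k$ is the size of the $k$-th arrival in the level. Also $\pi_k+\varphi_k\le1$ and $\sum_\ell c_\ell\rho_\ell=1$. Finally, let
$$D_k=\prod_{j\le k}(1-\pi_j),\qquad q_k=\pi_kD_{k-1},\qquad N_k=\mathbb E\Big[\prod_{j>k}(1-\pi_j)\Bigm|\mathcal F_k\Big].$$
We often use the identities $\sum_{j\le k}q_j=1-D_k$ and $D_kN_k=\mathbb E[D_n\mid\mathcal F_k]$.

## 3 Following the advice

> **Algorithm 1.** At step $k$, draw $J_k\in R\cup\{\bot\}$ from the advice $x_k$ and assign the arriving vertex to $J_k$.

Given the arrival sequence, the draws are independent. The expected coverage value is therefore
$$F=\sum_\ell c_\ell\,\mathbb E[1-D_n].$$

**Theorem 3.1.** *Every level satisfies $\mathbb E[1-D_n]\ge(1-1/e)\rho$. Hence $F\ge1-1/e$.*

The bound is tight: $n$ indistinguishable candidates for the owner give $D_n=(1-1/n)^n$. The proof uses the following potential, which is constructed in Appendix A. We write $\partial_0,\partial_1$ for derivatives in $y_0,y_1$.

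**Lemma 3.2.** *There are functions $V_t(y_0,y_1)$ and $G_t(a)\le3$ with the following properties.*

1. *$V$ is continuous on $[0,1]\times(0,\infty)^2$, continuously differentiable for $0<t<1$, and convex in $(y_0,y_1)$.*
2. *$V_0(1,y_1)=1/e$ for $y_1\le1$, and $V_1(y_0,y_1)=y_1$.*
3. *For $0<t<1$, $y_0,y_1>0$ and $a,b\ge0$,*
$$\partial_tV-ay_0\,\partial_0V+\Big(\frac{y_0-y_1}{t}-by_1\Big)\partial_1V\ \le\ y_0G_t(b)-(1-t)ay_0G_t(a)-tby_1G_t(b).\tag{1}$$

*Proof of Theorem 3.1.* **Case 1: $\rho=1$.** Let $v$ be the owner and fix $\varepsilon\in(0,1)$. For $i\in S\subseteq L$, let
$$p_i(S)=(1-\varepsilon)\Pr[v=i\mid\text{the data of the vertices in }S].$$
Define $y(\emptyset)=1$ and
$$y(S)=\frac1{|S|}\sum_{i\in S}(1-p_i(S))\,y(S-i).$$
Thus $y(S)\in(0,1]$ is the average of $\prod_{k\le|S|}(1-(1-\varepsilon)\pi_k)$ over all orders in which $S$ arrives first. It depends only on the data of $S$. By the recursion,
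$$a_t(S):=\frac{\sum_{i\in S}p_i(S)\,y(S-i)}{t\,y(S)}\quad\text{satisfies}\quad\frac1t\sum_{i\in S}\big(y(S)-y(S-i)\big)=-a_t(S)\,y(S).\tag{2}$$

Let $S_t$ contain each vertex with probability $t$, independently of everything else, and let $T=S_t-v$. Put
$$y_0=y(T),\quad y_1=y(T+v),\quad a=a_t(T),\quad b=a_t(T+v).$$
Let $h_t(T)=V_t(y(T),y(T+v))$ and $P(t)=\mathbb E[h_t(T)]$. Differentiating the product measure gives
$$P'(t)=\mathbb E\Big[\partial_tV+\frac1t\sum_{i\in T}\big(h_t(T)-h_t(T-i)\big)\Big].$$
By convexity,
$$h_t(T)-h_t(T-i)\le\big(y(T)-y(T-i)\big)\partial_0V+\big(y(T+v)-y(T+v-i)\big)\partial_1V.$$
Sum over $i\in T$ and apply (2) to $T$ and to $T+v$. In the second sum the term $i=v$ is missing. We get
$$P'(t)\le\mathbb E\Big[\partial_tV-ay_0\,\partial_0V+\Big(\frac{y_0-y_1}t-by_1\Big)\partial_1V\Big].\tag{3}$$

We now use calibration. The set $S_t$ equals $T$ with probability $1-t$ and $T+v$ otherwise. Therefore
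$$\begin{aligned}
\mathbb E\big[(1-t)ay_0G_t(a)+tby_1G_t(b)\big]
&=\frac1t\,\mathbb E\Big[\sum_{i\in S_t}p_i(S_t)\,y(S_t-i)\,G_t(a_t(S_t))\Big]\\
&=\frac{1-\varepsilon}t\,\mathbb E\big[\mathbf 1[v\in S_t]\,y(S_t-v)\,G_t(a_t(S_t))\big]\\
&=(1-\varepsilon)\,\mathbb E[y_0G_t(b)].
\end{aligned}$$
Together with (1) and (3), this gives $P'(t)\le\varepsilon\,\mathbb E[y_0G_t(b)]\le3\varepsilon$. Hence
$$\mathbb E[y(L)]=P(1)\le P(0)+3\varepsilon=1/e+3\varepsilon.$$
Letting $\varepsilon\to0$ yields $\mathbb E[D_n]\le1/e$.

**Case 2: $0<\rho<1$.** Condition on the existence of an owner, and mark the corresponding quantities with a bar. The order is still uniform and independent of the instance and the owner, so Case 1 applies. We have $\pi_k=\bar\pi_k\Pr[\tau<\infty\mid\mathcal F_k]\le\bar\pi_k$. Thus
$$\mathbb E[1-D_n]=\sum_k\mathbb E[\pi_kD_{k-1}]=\rho\,\bar{\mathbb E}[D_{\tau-1}]\ge\rho\,\bar{\mathbb E}[\bar D_{\tau-1}]=\rho\,\bar{\mathbb E}[1-\bar D_n]\ge(1-1/e)\rho.$$
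The case $\rho=0$ is trivial. ∎

### 3.1 Where the advice is wasted

The *waste* of a level is $\omega=\rho-\mathbb E[1-D_n]$, so that $\sum_\ell c_\ell\omega_\ell=1-F$. Both improvements rely on the next bound.

**Lemma 3.3.** *For every stopping time $T$ with values in $\{1,\dots,n,\infty\}$,*
$$\omega\le\mathbb E\Big[\sum_{j<T}q_j\varphi_j\Big]+\mathbb E\big[D_n\mathbf 1[T<\infty]\big].$$

*Proof.* Since $\varphi_j=\mathbb E[\sum_{k>j}\pi_k\mid\mathcal F_j]$, we have
$$\omega=\mathbb E\sum_k\pi_k(1-D_{k-1})=\mathbb E\sum_jq_j\varphi_j.$$
On the event $T<\infty$, the same computation gives
$$\mathbb E\Big[\sum_{j>T}q_j\varphi_j\Bigm|\mathcal F_T\Big]=\mathbb E\Big[\sum_{k>T}\pi_k(D_T-D_{k-1})\Bigm|\mathcal F_T\Big]=D_T(\varphi_T-1+N_T).$$
Also $q_T\varphi_T\le q_T(1-\pi_T)=\pi_TD_T$. As $\pi_T+\varphi_T\le1$, the terms with $j\ge T$ contribute at most $D_TN_T=\mathbb E[D_n\mid\mathcal F_T]$. ∎

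## 4 Edge-weighted matching with free disposal

Algorithm 1 ignores the assignments it has already made. We now let it occasionally draw a second candidate and keep the more useful one.

Let $U_{\ell,k}$ be the value of $U_\ell$ after step $k$. The *score* of $r$ at step $k$ is
$$m_r=\sum_{\ell\text{ of }r}c_\ell\,s_{\ell,k}\,U_{\ell,k-1}\,N_{\ell,k},\qquad m_\bot=0.$$
This is the expected increase in the final coverage value from choosing $r$, if Algorithm 1 is used afterwards.

> **Algorithm 2** (parameter $\lambda$). At step $k$, draw $J_k$ and $J'_k$ independently from the advice $x_k$, and toss a coin that shows heads with probability $\lambda$. If it shows heads and $m_{J'_k}>m_{J_k}$, assign the vertex to $J'_k$. Otherwise assign it to $J_k$.

**Theorem 4.1.** *For edge-weighted matching with free disposal, Algorithm 2 with $\lambda=1/3$ has expected value at least $0.6326$.*

With Lemma 2.1, this proves the first part of Theorem 1.1. We begin with an identity that holds for both problems.

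**Lemma 4.2.** *Algorithm 2 satisfies $\mathbb E[f]=F+\frac\lambda2\sum_k\mathbb E\,|m_{J_k}-m_{J'_k}|$.*

*Proof.* Let $\Psi_k=\sum_\ell c_\ell(1-U_{\ell,k}N_{\ell,k})$, so that $\Psi_0=F$ and $\Psi_n=f$. If step $k$ chooses $r$, then
$$\Psi_k=\sum_\ell c_\ell(1-U_{\ell,k-1}N_{\ell,k})+m_r.$$
Choosing $J_k$ gives $\Psi_k$ the mean $\sum_\ell c_\ell\big(1-U_{\ell,k-1}(1-\pi_{\ell,k})N_{\ell,k}\big)$. Since $\mathbb E[(1-\pi_k)N_k\mid\mathcal F_{k-1}]=N_{k-1}$, and past coins carry no further information about future arrivals, this choice has zero drift. Algorithm 2 adds $\lambda\,\mathbb E(m_{J'_k}-m_{J_k})^+$. By symmetry this is the stated term. ∎

For each level, let $H_k=\sum_{i<j\le k}q_iq_j$. This quantity measures how much the proposals to the level are spread over several steps. The next lemma turns it into a gain, and the one after shows that it cannot be small when the waste is large.

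**Lemma 4.3.** *For matching and $\lambda=1/3$, we have $\mathbb E[f]\ge F+\frac16\sum_\ell c_\ell\,\mathbb E[D_nH_n]$.*

*Proof.* Fix $k$ and condition on $\mathcal F_k$. The actual assignments depend on one another, so we bracket them by events that are independent across steps. For $j<k$, say that

- step $j$ *may go* to $r$ if $J_j=r$, or if the coin shows heads and $J'_j=r$;
- step $j$ *must go* to $r$ if $J_j=r$ and either the coin shows tails or $J'_j=r$.

These events fail with probabilities $(1-x_{j,r})(1-\lambda x_{j,r})$ and $(1-x_{j,r})(1+\lambda x_{j,r})$, respectively.

Consider a level of $r$ and the steps $j<k$ that have size $1$ in it. Call the level *surely free* if none of these steps may go to $r$. Call it *surely covered* if one of them must go to $r$. Writing $D=D_{k-1}$, the two probabilities are
$$\alpha=D\prod_{j<k}(1-\lambda\pi_j),\qquad\beta=1-D\prod_{j<k}(1+\lambda\pi_j).$$
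With $Y=\sum_{j<k}\pi_j$ we have
$$0\le1-\alpha-\beta\le2e^{-Y}\sinh(Y/3)=e^{-2Y/3}-e^{-4Y/3}\le\tfrac14.\tag{4}$$
The function $u\mapsto1-\prod_j(1-u\pi_j)$ is concave on $[0,1]$, so
$$\alpha\ge D^2,\qquad\beta\ge1-\prod_{j<k}\big(1-\tfrac23\pi_j\big)\ge\tfrac23(1-D).\tag{5}$$

If a level of $r$ is uncovered, so are all higher levels of $r$. Starting from $0$, lay out consecutive intervals of lengths $c_\ell s_{\ell,k}N_{\ell,k}$, from the highest level to the lowest. For $z$ in the interval of $\ell$, we have $m_r>z$ exactly when $\ell$ is uncovered. Let $\alpha_r(z),\beta_r(z)$ be the two probabilities for that level. Beyond the last interval, and for $r=\bot$, put $(\alpha_r,\beta_r)=(0,1)$.

Let $r\ne r'$. At any one step, "may go to $r$" and "must go to $r'$" are disjoint events. Conditioning on the failure of the first therefore cannot make the second less likely. By independence across steps,
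$$\Pr[m_r>z\ge m_{r'}]\ge\alpha_r(z)\beta_{r'}(z).$$

Abbreviate the four probabilities by $\alpha,\beta,\alpha',\beta'$, and let $\sigma=\alpha+\beta$ and $\sigma'=\alpha'+\beta'$. For $p=\alpha/\sigma$ and $p'=\alpha'/\sigma'$ we have
$$p(1-p')+p'(1-p)\ge p(1-p)+p'(1-p').$$
Multiplying by $\sigma\sigma'$ and using (4) gives
$$\alpha\beta'+\alpha'\beta\ge\frac{\sigma'}\sigma\alpha\beta+\frac\sigma{\sigma'}\alpha'\beta'\ge\tfrac34(\alpha\beta+\alpha'\beta').$$
Integrating over $z$, we get $\mathbb E|m_r-m_{r'}|\ge\frac34(I_r+I_{r'})$, where $I_r=\int_0^\infty\alpha_r\beta_r\,dz$. Averaging over the two draws and applying (5),
$$\mathbb E\big[|m_{J_k}-m_{J'_k}|\bigm|\mathcal F_k\big]\ge\tfrac32\sum_rx_{k,r}(1-x_{k,r})I_r\ge\sum_\ell c_\ell\,\pi_k(1-\pi_k)N_kD_{k-1}^2(1-D_{k-1}).$$
Now $(1-\pi_k)D_{k-1}N_k=\mathbb E[D_n\mid\mathcal F_k]$ and $\pi_kD_{k-1}(1-D_{k-1})=H_k-H_{k-1}$. Summing over $k$ and applying Lemma 4.2 finishes the proof. ∎

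**Lemma 4.4.** *For every level and every $Z>0$, we have $\omega\le(\frac14+Z)\rho+\mathbb E[D_nH_n]/Z$.*

*Proof.* Fix $z\ge0$ and let $T$ be the first step with $H_T>z$. Let $Q=\sum_{j<T,\ j\le\tau}q_j$ if $\tau<\infty$, and $Q=0$ otherwise. Since $\pi_j\ge q_j$,
$$\mathbb E[Q]=\mathbb E\sum_{j<T}q_j(\varphi_j+\pi_j)\ge\mathbb E\sum_{j<T}q_j\varphi_j+\mathbb E\sum_{j<T}q_j^2.$$
By the choice of $T$,
$$\mathbb E[Q^2]\le\mathbb E\sum_{j<T}q_j^2+2z\rho.$$
Since $\mathbb E[Q-Q^2]\le\rho/4$, we get $\mathbb E\sum_{j<T}q_j\varphi_j\le(\frac14+2z)\rho$. Lemma 3.3 now gives
$$\omega\le(\tfrac14+2z)\rho+\mathbb E\big[D_n\mathbf 1[H_n>z]\big].$$
Average this over $z$ uniform in $[0,Z]$. ∎

*Proof of Theorem 4.1.* If $F\ge0.6327$, the claim follows from Lemma 4.2. Otherwise $\sum_\ell c_\ell\omega_\ell>0.3673$. Lemma 4.4 with $Z=0.058$ then gives
$$\sum_\ell c_\ell\,\mathbb E[D_nH_n]\ge0.058\,(0.3673-0.308)>0.0034.$$
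By Theorem 3.1 and Lemma 4.3, the expected value is at least $1-1/e+0.0034/6>0.6326$. ∎

## 5 AdWords with arbitrary bids

With small bids the state of a budget is almost deterministic, so a second draw need not help. In that case, however, the true revenue exceeds the coverage value. We show that one of these two gains is always available.

**Theorem 5.1.** *For AdWords, either Algorithm 1, or Algorithm 2 with $\lambda=10^{-12}$, has expected revenue at least $1-1/e+10^{-25}$.*

With Lemma 2.1, this proves the second part of Theorem 1.1.

Fix $r$ and write $x_k=x_{k,r}$. Note that $1-\pi_k=(1-s_k)+s_k(1-x_k)$. Colour step $k$ *red* if $1-s_k\ge(1-\pi_k)/2$, and *blue* otherwise. A blue step has $s_k(1-x_k)\ge(1-\pi_k)/2$.

Let $K^{\rm red}_k$ be the sum of $\pi_i\pi_j$ over pairs of red steps $i<j\le k$. Define $K^{\rm blue}_k$ in the same way, and let $K_k=K_k^{\rm red}+K_k^{\rm blue}$.

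**Lemma 5.2.** *The expected revenue of Algorithm 1 is at least $F+\frac1{16}\sum_rB_r\,\mathbb E[D_n^2K^{\rm red}_n]$.*

*Proof.* Consider the sizes actually assigned to $r$. Let $\Sigma$ be their sum, $U=\prod_j(1-s_j)$ and $E_2=\sum_{i<j}s_is_j$. We claim that
$$\min\{1,\Sigma\}-(1-U)\ge E_2U^2.$$
If $\Sigma\le1$, the left side equals $\sum_{i<j}s_is_j\prod_{h<i}(1-s_h)\ge E_2U$. If $\Sigma>1$, it equals $U$, and $E_2U\le\frac12\Sigma^2e^{-\Sigma}\le1$. This proves the claim.

Given the arrival sequence, independence and Jensen's inequality show that the mean of $E_2U^2$ is at least
$$\sum_{i<j}\pi_i(1-s_i)^2\,\pi_j(1-s_j)^2\prod_{h\ne i,j}(1-\pi_h)^2,$$
where the indices now range over all steps. Each red pair contributes at least $\pi_i\pi_jD_n^2/16$. ∎

**Lemma 5.3.** *Algorithm 2 satisfies $\mathbb E[f]\ge F+\lambda\big(\frac14\sum_rB_r\,\mathbb E[D_n^2K^{\rm blue}_n]-2\lambda\big)$.*

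*Proof.* Let $U^\circ$ and $m^\circ$ be the state and the scores obtained by always using the first draws. Step $j$ can make the two states of $r$ differ only if its coin shows heads and one of its draws is $r$. Hence
$$\mathbb E\big[|U_{k-1}-U^\circ_{k-1}|\bigm|\mathcal F_k\big]\le2\lambda\sum_{j<k}\pi_j.$$
Since $\mathbb E\sum_{j<k}\pi_j\pi_k=\mathbb E\sum_j\pi_j\varphi_j\le\rho$, it follows that $\sum_k\mathbb E|m_{J_k}-m^\circ_{J_k}|\le2\lambda$. The same holds for $J_k'$. By Lemma 4.2,
$$\mathbb E[f]\ge F+\lambda\Big(\tfrac12\sum_k\mathbb E|m^\circ_{J_k}-m^\circ_{J'_k}|-2\lambda\Big).\tag{6}$$

Condition on $\mathcal F_k$ and let $u_r(z)=\Pr[m^\circ_r>z]$. When balls are thrown independently into bins, the ball–bin indicators are negatively associated [25]. In particular, two decreasing events that depend on different bins have nonpositive covariance. Thus for $r\ne r'$,
$$\mathbb E|m^\circ_r-m^\circ_{r'}|\ge\int(u_r+u_{r'}-2u_ru_{r'})\,dz\ge\int u_r(1-u_r)\,dz+\int u_{r'}(1-u_{r'})\,dz.$$
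The integral $\int u_r(1-u_r)\,dz$ is half the expected distance between two independent copies of $m_r^\circ$. Since $U^\circ\in[0,1]$, it is at least $B_rs_kN_k\operatorname{Var}(U^\circ_{k-1})$. Therefore
$$\tfrac12\,\mathbb E\big[|m^\circ_{J_k}-m^\circ_{J'_k}|\bigm|\mathcal F_k\big]\ge\sum_rB_r\,\pi_k(1-x_k)N_k\operatorname{Var}(U^\circ_{k-1}).\tag{7}$$
By independence,
$$\operatorname{Var}(U^\circ_{k-1})=\prod_{j<k}\big((1-\pi_j)^2+\pi_js_j(1-x_j)\big)-D_{k-1}^2\ge\tfrac12D_{k-1}^2\sum_{j<k,\ j\text{ blue}}\pi_j.$$
If $k$ is blue, then $1-x_k\ge(1-\pi_k)/2$. So the term of $r$ in (7) is at least
$$\tfrac14B_r\,D_{k-1}\,\mathbb E[D_n\mid\mathcal F_k]\,\big(K^{\rm blue}_k-K^{\rm blue}_{k-1}\big).$$
Use $D_{k-1}\ge D_n$, sum over $k$, and substitute in (6). ∎

**Lemma 5.4.** *For every $\eta>0$, we have $\omega\le(\frac13+5\eta)\rho+\mathbb E[D_n^2K_n]/(4\eta^4)$.*

*Proof.* Apply Lemma 3.3 with $T$ the first step at which $K_T>\eta^2$. The *pivot* of a colour is the first step at which the total $\pi$-mass of that colour reaches $\eta$. We bound three contributions.

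*Steps before $T$ that are not pivots.* Each colour has mass less than $\eta$ before its pivot. It has mass at most $\eta$ strictly between its pivot and $T$, by the choice of $T$. So these steps have total mass at most $4\eta$ on every arrival sequence. Replacing $\varphi_j$ by $\mathbf 1[j<\tau<\infty]$ shows that they contribute at most $4\eta\rho$.

*The pivots.* Let $\pi,\varphi$ be the values at the earlier pivot. Every step has $\pi_j\varphi_j\le(\pi_j+\varphi_j)/4$. Conditional on the history up to the earlier pivot, the later one therefore contributes at most $(1-\pi)\varphi/4$. Together they contribute at most
$$\frac{\varphi(1+3\pi)}4\le\frac{\pi+\varphi}3.$$
The inequality holds because $9\pi\varphi\le(4\pi+\varphi)(\pi+\varphi)\le4\pi+\varphi$. In expectation the contribution is at most $\rho/3$.

*The last term of Lemma 3.3.* We have $D_n\le\eta^2+D_n^2/(4\eta^2)$, and $\Pr[K_n>\eta^2]\le\Pr[\sum_j\pi_j>\eta]\le\rho/\eta$. Hence
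$$\mathbb E\big[D_n\mathbf 1[K_n>\eta^2]\big]\le\eta\rho+\frac{\mathbb E[D_n^2K_n]}{4\eta^4}.$$
Adding the three bounds proves the lemma. ∎

*Proof of Theorem 5.1.* If $F\ge0.6322$, Algorithm 1 suffices. Otherwise $\sum_rB_r\omega_r>0.3678$, and Lemma 5.4 with $\eta=0.005$ gives
$$\sum_rB_r\,\mathbb E[D_n^2K_n]\ge4\eta^4\cdot0.009>2\cdot10^{-11}.$$
One colour contributes at least $10^{-11}$. If it is red, Lemma 5.2 gives revenue at least $F+10^{-11}/16$. If it is blue, Lemma 5.3 gives revenue at least $F+5\cdot10^{-25}$. In both cases Theorem 3.1 completes the proof. ∎

## 6 Conclusion

Analysing calibrated advice under arbitrary correlations gives algorithms that need no advice. In this way we showed that random order is strictly easier than adversarial order for edge-weighted matching with free disposal and for AdWords.

Three questions remain. Can the barrier be broken in polynomial time? What are the optimal ratios, which we expect to be well above ours? And can $1-1/e$ be reached in random order for arbitrary monotone submodular valuations, where a decomposition into levels is not available?

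## References

1. A. Antoniadis, T. Gouleakis, P. Kleer, P. Kolev. Secretary and online matching problems with machine learned advice. arXiv:2006.01026.
2. J. Feldman, N. Korula, V. Mirrokni, S. Muthukrishnan, M. Pál. Online ad assignment with free disposal. WINE 2009.
3. A. Mehta, A. Saberi, U. Vazirani, V. Vazirani. AdWords and generalized online matching. J. ACM, 2007.
4. R. Karp, U. Vazirani, V. Vazirani. An optimal algorithm for on-line bipartite matching. STOC 1990.
5. T. Kesselheim, K. Radke, A. Tönnis, B. Vöcking. An optimal online algorithm for weighted bipartite matching and extensions to combinatorial auctions. ESA 2013.
6. C. Karande, A. Mehta, P. Tripathi. Online bipartite matching with unknown distributions. STOC 2011.
7. M. Mahdian, Q. Yan. Online bipartite matching with random arrivals. STOC 2011.
8. Z. Huang, Z. G. Tang, X. Wu, Y. Zhang. Online vertex-weighted bipartite matching: beating 1−1/e with random arrivals. ACM Trans. Algorithms, 2019.
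9. N. Devanur, T. Hayes. The AdWords problem: online keyword matching with budgeted bidders under random permutations. EC 2009.
10. N. Korula, V. Mirrokni, M. Zadimoghaddam. Online submodular welfare maximization: greedy beats 1/2 in random order. STOC 2015; arXiv:1712.05450.
11. N. Buchbinder, M. Feldman, Y. Filmus, M. Garg. Online submodular maximization: beating 1/2 made simple. IPCO 2019.
12. X. Bei, Z. G. Tang, W. Wu. Beating one half for online bipartite matching with reusable resources. arXiv:2610.01993.
13. N. Devanur, K. Jain, B. Sivan, C. Wilkens. Near optimal online algorithms and fast approximation algorithms for resource allocation problems. EC 2011.
14. M. Kapralov, I. Post, J. Vondrák. Online submodular welfare maximization: greedy is optimal. SODA 2013.
15. M. Fahrbach, Z. Huang, R. Tao, M. Zadimoghaddam. Edge-weighted online bipartite matching. FOCS 2020.
16. A. Farhadi, M. Hajiaghayi. A 0.6-competitive algorithm for edge-weighted online bipartite matching with free disposal. arXiv:2611.06896.
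17. Z. Huang, Q. Zhang, Y. Zhang. AdWords in a panorama. FOCS 2020.
18. D. Panigrahi, I. Zhang. The competitive ratio of online budgeted allocation is strictly smaller than 1−1/e. arXiv:2610.41136.
19. Z. G. Tang, J. Wu, H. Wu. (Fractional) online stochastic matching via fine-grained offline statistics. STOC 2022.
20. V. Manshadi, S. Oveis Gharan, A. Saberi. Online stochastic matching: online actions based on offline statistics. Math. Oper. Res., 2012.
21. D. Bertsekas, J. Tsitsiklis, C. Wu. Rollout algorithms for combinatorial optimization. J. Heuristics, 1997.
22. A. Yao. Probabilistic computations: toward a unified measure of complexity. FOCS 1977.
23. G. Goel, A. Mehta. Online budgeted matching in random input models with applications to AdWords. SODA 2008.
24. H. Abdi, K. Banihashem, M. Hajiaghayi, D. Mittal. Optimal submodular secretary and beyond. arXiv:2611.17292.
25. D. Dubhashi, D. Ranjan. Balls and bins: a study in negative dependence. Random Structures & Algorithms, 1998.

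## A Proof of Lemma 3.2

Subsection A.1 defines the functions and reduces (1) to an inequality without $a$ and $b$. Subsections A.2 and A.3 verify that inequality on the two sides of the diagonal. Notation in this appendix is local.

### A.1 Construction

Let $d=y_1-y_0$, $A=\frac23(1-t)$ and $B=\frac53t$. Define
$$\Phi=\begin{cases}\frac27(1-t)\,d^2/y_1&\text{if }y_1\ge y_0,\\[2pt] \sqrt{(A+B)(Ay_0^2+By_1^2)}-Ay_0-By_1&\text{if }y_1\le y_0,\end{cases}$$
$$V_t=e^{t-1}\big((1-t)^2y_0+t(2-t)y_1+\Phi\big).$$
For $0<t<1$, let $G_t(a)=e^{t-1}(1+\gamma(a))$, where
$$\gamma(a)=-\frac{t(1+k)(a-1)}{a+k},\qquad k=\begin{cases}5&\text{if }a\le1,\\ 2/(3t)&\text{if }a>1.\end{cases}$$

Both pieces of $\Phi$ are convex and homogeneous of degree one. Both vanish on the diagonal together with their gradients. Hence $\Phi$ is convex and continuously differentiable. The boundary values of $V$ follow by substitution, and $G_t\le1+\frac65<3$. It remains to prove (1).

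Write $\Phi_0,\Phi_1$ for the derivatives of $\Phi$ in $y_0,y_1$. Let $A_k=tk(1-t)$ and $B_k=t(1+tk)$. For $k=2/(3t)$ these equal $A$ and $B$. We use Euler's identity $\Phi=y_0\Phi_0+y_1\Phi_1$ and the identities
$$a\gamma(a)+t(a-1)=-\frac{tk(a-1)^2}{a+k},\qquad\gamma(b)+t(b-1)=\frac{t(b-1)^2}{b+k}.$$
They show that the left side of (1) minus the right side equals $e^{t-1}(Q+T_a+T_b)$, where
$$Q=\partial_t\Phi-\frac{d\,\Phi_1}t,\qquad T_a=y_0\Big((1-a)\Phi_0-\frac{A_k(a-1)^2}{a+k}\Big),$$
$$T_b=y_1\Big((1-b)\Phi_1-\frac{B_k(b-1)^2}{b+k}\Big)+d\,\gamma(b).$$
In $T_a$ the value of $k$ is determined by $a$, and in $T_b$ by $b$.

Substitute $\hat a=(a+k)/(1+k)$ and $\hat b=(b+k)/(1+k)$. Then
$$T_a=(1+k)\,y_0\big(\Phi_0+2A_k-(A_k+\Phi_0)\hat a-A_k/\hat a\big),$$
$$T_b=(1+k)\big(y_1(\Phi_1+2B_k)-td-y_1(B_k+\Phi_1)\hat b-(B_ky_1-td)/\hat b\big).$$
Whenever the radicands below are nonnegative, the AM–GM inequality gives
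$$T_a\le(1+k)\,y_0\big(\sqrt{A_k+\Phi_0}-\sqrt{A_k}\big)^2,\tag{8}$$
$$T_b\le(1+k)\big(\sqrt{y_1(B_k+\Phi_1)}-\sqrt{B_ky_1-td}\big)^2.\tag{9}$$
If $d=0$, then $Q=0$ and $T_a,T_b\le0$, so (1) holds.

### A.2 The case $y_1>y_0$

By homogeneity take $y_1=1$ and $y_0=1-s$, with $0<s<1$. Let $\mu=\frac47(1-t)\le A$. Then $\Phi_0=-\mu s$, $\Phi_1=\mu s(1-s/2)$, and
$$-Q/s^2=\tfrac27+\mu(1-s/2)/t.\tag{10}$$

If $a\le1$, then $T_a\le0$. If $a>1$, use (8) with $k=2/(3t)$. We have $\sqrt{A-\mu s}\ge\sqrt{A(1-s)}$ and $8(1-s)\le(2-s)(1+\sqrt{1-s})^2$. So in both cases
$$\frac{T_a}{s^2}\le\frac{(1+k)\mu^2(2-s)}{8A}=\frac{(3t+2)(1-t)(2-s)}{49t}.\tag{11}$$

If $b\ge1$, then $T_b\le0$. If $b<1$, use (9) with $k=5$. We have $(\sqrt X+\sqrt Y)^2\ge X+3Y$ for $X\ge Y\ge0$, and $\Phi_1\ge\mu s/2$. So in both cases
$$\frac{T_b}{s^2}\le\frac{6\,\big(t+\mu(1-s/2)\big)^2}{4t(1+5t)-3ts+\mu s/2}.\tag{12}$$

The right sides of (10) and (11) are affine in $s$. That of (12) is convex, being the square of an affine function divided by a positive affine function. It therefore suffices to check that (11) and (12) sum to at most (10) at $s=0$ and at $s=1$.

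At $s=0$, multiplying by $49t/2$ gives the condition
$$(3t+2)(1-t)+\frac{3(4+3t)^2}{4(1+5t)}\le7(2-t).$$
This is equivalent to $t(136-175t+60t^2)\ge0$. The quadratic has negative discriminant.

At $s=1$, multiplying by $49t$ gives the condition
$$(3t+2)(1-t)+\frac{42t(2+5t)^2}{140t^2+5t+2}\le14.$$
This is equivalent to $(1-t)(24-86t+755t^2-420t^3)\ge0$. The second factor is at least $24-86t+335t^2$, which also has negative discriminant.

### A.3 The case $y_1<y_0$

Take $y_0=1$ and $y_1=\xi<1$. Put
$$\theta=\frac A{A+B},\qquad u=\sqrt{\theta+(1-\theta)\xi^2},\qquad p=\frac{u-\xi}{1-\xi}\in(0,1),\qquad C=\frac{(1-\xi)^2}u.$$
Then $\Phi_0=A(1-u)/u\ge0$, $\Phi_1=-B(u-\xi)/u\le0$, and
$$\partial_t\Phi=\frac{5(u-\xi)^2-2(1-u)^2}{6u}.$$
It follows that
$$Q/C=-\tfrac13-p+\tfrac12p^2.\tag{13}$$

If $a\ge1$, then $T_a\le0$. If $a<1$, then (8) with $k=5$ gives $T_a\le3\Phi_0^2/(10t(1-t))$. Now
$$\frac{A^2}{t(1-t)}=\frac{10}9\cdot\frac AB,\qquad\frac AB=\frac{u^2-\xi^2}{1-u^2}=\frac{p(u+\xi)}{(1-p)(1+u)},\qquad(1-p)\xi=u-p.$$
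So in both cases, maximizing over $p$ in the second inequality,
$$\frac{T_a}C\le\frac13\Big(\frac{2p}{1+u}-\frac{p^2}u\Big)\le\frac u{3(1+u)^2}\le\frac1{12}.\tag{14}$$

If $b\le1$, then $T_b\le0$. If $b>1$, use (9) with $k=2/(3t)$. With $M=(3+2\xi)/5$, it reads
$$T_b\le\frac{5(A+B)}{3u}\big(\sqrt{uM}-\xi\big)^2.$$
Here
$$0\le\sqrt{uM}-\xi\le\frac{u+M}2-\xi=\frac{1-\xi}2\Big(p+\frac35\Big).$$
Moreover, $A+B=10/(3(2+3\theta))$. Since $u\ge p$, we have $\theta=p(u+\xi)/(1+\xi)\ge p^2$. So in both cases
$$\frac{T_b}C\le\frac{(3+5p)^2}{18(2+3p^2)}.\tag{15}$$

Add (13), (14) and (15), and write $\bar p=1-p$. We obtain
$$\frac{Q+T_a+T_b}C\le-\frac{p\,\big[\bar p\,(12\bar p^2-23p\bar p+26p^2)+7p^3\big]}{36(2+3p^2)}\le0,$$
because $23^2<4\cdot12\cdot26$. This proves (1) and completes the proof of Lemma 3.2. ∎
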